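# Efficient estimation of a multivariate survival function under arbitrary independent right censoring

Claude

*Autonomous unpublished manuscript*

**Abstract**

When several event times are recorded on each unit and each may be right censored, the nonparametric maximum likelihood estimator of their joint survival function can be inconsistent. Explicit alternatives are generally inefficient, and existing efficiency results need additional information on the censoring times or conditions on the underlying distributions. We construct a closed-form estimator that is locally asymptotically minimax in every dimension and at every pair of independent failure and censoring distributions. These may be continuous, discrete or singular, and the censoring times need not be observed. The only requirement is a positive probability of being at risk at the time point of interest. With the customary bounded follow-up, the estimator attains the semiparametric information bound. The procedure corrects a product of Kaplan–Meier estimators by ridge regression on concordance statistics, which arise from exchanging the censoring vectors of two units. We also establish weak convergence, consistent variance estimation, and the asymptotic equivalence of a version that is a proper survival function.

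## 1. Introduction

The joint survival function is the basic summary of dependent event times, such as times to loss of vision in two eyes or times to disease progression and death. For a single event time, the estimator of Kaplan and Meier (1958) requires no model for the failure or censoring distribution, and it is efficient (Wellner, 1982). Finding an estimator with both properties for two or more event times is a long-standing problem. A unit censored in only one coordinate is known to lie on a half-line that typically contains no other observation. As a result, nonparametric maximum likelihood can be inconsistent (Tsai et al., 1986).

One line of work uses explicit representations of the survival function. Examples include Campbell and Földes (1982), Dabrowska (1988), and Prentice and Cai (1992). The last two estimators are efficient when all failure and censoring times are mutually independent (Gill et al., 1995), but not in general. Recently, Ertefaie et al. (2026) combined a modified self-consistency equation with the highly adaptive lasso. Their theory requires conditional hazard densities of bounded sectional variation, and they note that their estimator need not be efficient.

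The closest result to ours is that of van der Laan (1996). Under regularity conditions, he proved efficiency in two dimensions of a maximum likelihood estimator based on slightly coarsened data, provided that the censoring times are always observed or are discrete. For the remaining case, he proposed simulating censoring times and left the behavior of that variant as a conjecture. The locally efficient estimator of Quale et al. (2006) attains the information bound when it is supplied with suitably consistent estimators of both distributions. To our knowledge, no estimator has been shown to be efficient throughout the model, even in two dimensions.

Here we construct such an estimator. Our contributions consist of:

(i) deriving concordance identities for pairs of observations, and showing that they capture all the efficiency that independent censoring makes available;

(ii) building from them a closed-form estimator with an asymptotic expansion that is uniform over the model;

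(iii) proving that this estimator is locally asymptotically minimax at every law, and that it attains the information bound at every law with bounded follow-up.

Several ingredients have precedents. Exploiting a growing collection of moment restrictions to approach an information bound goes back at least to Chamberlain (1987), and Carrasco and Florens (2000) used ridge regularization for a continuum of restrictions. Concordance of two units at their componentwise minimum appears in Oakes (1989), and Tsai (1990) used a conditional Kendall's tau to test independence under truncation. The main new step is the second part of (i), which we prove without densities or support conditions.

## 2. Problem setup

### 2.1. Data structure and notation

Let $T\in(0,\infty)^d$ and $C\in[0,\infty]^d$ be independent vectors of failure and censoring times. We observe $Z=(Z_1,\dots,Z_d)$, where $Z_j=(Y_j,\Delta_j)$, $Y_j=T_j\wedge C_j$ and $\Delta_j=1(T_j\le C_j)$. The model $\mathcal M$ consists of all laws $P$ of $Z$ that arise in this way. The sample $Z^{(1)},\dots,Z^{(n)}$ is drawn independently from $P$ and has empirical measure $\mathbb P_n$. We write $Pf=\int f\,dP$ and read vector inequalities componentwise.

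For $x\in[0,\infty)^d$, let
$$S(x)=\mathrm{pr}(T>x),\qquad G(x)=\mathrm{pr}(C\ge x),\qquad H(x)=S(x)G(x).$$
The at-risk indicator $R_j(v)=1(T_j>v,\,C_j\ge v)$ is a function of $Z_j$, and $H(x)=E\prod_jR_j(x_j)$. We estimate $S$ on $D=\{x:H(x)>0\}$, and write $D_\eta=\{x:H(x)\ge\eta\}$.

Let $\mathcal B$ be the class of sets $\prod_j\{(I_j\times\{1\})\cup(J_j\times\{0\})\}$, where $I_j$ and $J_j$ are possibly empty intervals. We use the Kolmogorov distance $\|Q-P\|_{\mathcal B}=\sup_{B\in\mathcal B}|Q(B)-P(B)|$.

Laws without densities are common in this model.

**Example 1** (common follow-up). If all event times on a unit are censored together, then $C$ is concentrated on the diagonal.

**Example 2** (shared events). If $T_1$ is progression-free survival and $T_2$ is overall survival, then $T_1\le T_2$, usually with positive probability of equality.

### 2.2. A preliminary estimator

Following Campbell and Földes (1982), we move from $0$ to $t$ one coordinate at a time. Put $R_{<j}=\prod_{i<j}R_i(t_i)$. For any law $Q$ on the sample space with $Q\prod_jR_j(t_j)>0$, and for $v\le t_j$, define
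$$N_j(v)=Q\{R_{<j}\Delta_j1(Y_j\le v)\},\quad H_j(v)=Q\{R_{<j}R_j(v)\},\quad \bar H_j(v)=Q\{R_{<j}1(Y_j\ge v)\}.$$
Let $d\Lambda_j=dN_j/\bar H_j$, and let $p_j(v)$ be the product integral of $1-d\Lambda_j$ over $(0,v]$. Set $\Psi_t(Q)=\prod_jp_j(t_j)$ and
$$\phi_{Q,t}(z)=-\Psi_t(Q)\sum_{j=1}^dR_{<j}\left\{\frac{\delta_j1(y_j\le t_j)}{H_j(y_j)}-\int_{(0,y_j\wedge t_j]}\frac{d\Lambda_j}{H_j}\right\}.$$
If $Q\prod_jR_j(t_j)=0$, we set both to zero.

For $P\in\mathcal M$ and $t\in D$, $\Lambda_j$ is the cumulative hazard of $T_j$ given that $T_i>t_i$ for all $i<j$. Hence $\Psi_t(P)=S(t)$. The estimator $\Psi_t(\mathbb P_n)$ is a product of $d$ Kaplan–Meier estimators. Its influence function $\phi_t=\phi_{P,t}$ is assembled from that of Reid (1981) and satisfies
$$E(\phi_t\mid T)=1(T>t)-S(t),\qquad E(\phi_t\mid C)=0.\tag{1}$$

## 3. Concordance identities for censored pairs

### 3.1. Exchanging censoring vectors

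Order the points $(y,\delta)$ by time, placing a failure before a censoring at the same time. For two observations $Z$ and $\tilde Z$, let $M_j$ be the earlier of $Z_j$ and $\tilde Z_j$. Let $s_j$ be $-1$, $0$ or $1$ according to whether $Z_j$ precedes, equals or follows $\tilde Z_j$. Put $s_j^*=s_j$ if $M_j$ is a failure, and $s_j^*=-s_j$ if $M_j$ is a censoring.

**Theorem 1** (exchange identity). *If $Z$ and $\tilde Z$ are independent draws from $P\in\mathcal M$, then $(M,s)$ and $(M,s^*)$ have the same distribution.*

For instance, take $d=2$ and consider pairs for which $M_1$ is a failure and $M_2$ is a censoring. Given $M$, such a pair is as likely to be concordant as discordant.

We collect these identities in one bounded kernel. Let $\omega$ be the probability measure on $[0,\infty)^d\times\{0,1\}^d\times\{-1,0,1\}^d$ with independent coordinates, standard exponential on $[0,\infty)$ and uniform otherwise. Let $\mathcal H=L_2(\omega)$, with inner product $\langle\cdot,\cdot\rangle$. Define $\psi(M,s)\in\mathcal H$ at $(x,\delta,e)$ as the indicator that the times of $M$ are at most $x$, its event indicators equal $\delta$, and $s=e$. Set
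$$\kappa(Z,\tilde Z)=\tfrac12\{\psi(M,s)+\psi(M,-s)-\psi(M,s^*)-\psi(M,-s^*)\},$$
and let $u_Q(z)=2\int\kappa(z,\tilde z)\,Q(d\tilde z)$ and $u=u_P$. The kernel $\kappa$ is symmetric and bounded by one. By Theorem 1, it has mean zero throughout $\mathcal M$.

### 3.2. Completeness of the identities

The perturbations of $P$ that preserve the identities to first order form the space
$$\mathcal W=\{h\in L_2(P):Ph=0,\ P(hu)=0\}.$$
Let $\phi_t^*$ be the orthogonal projection of $\phi_t$ onto $\mathcal W$, and let $\sigma^2(t)=P(\phi_t^{*2})$.

**Theorem 2** (completeness). *Let $P\in\mathcal M$ and $h\in\mathcal W$. Put $m(x)=P(h\phi_x)$ for $x\in D$ and $m(x)=0$ otherwise. There is a function $g=g(T,C)$ with $Eg^2\le Ph^2$ such that, for every $x$,*
$$E\{g\,1(T>x)\mid C\}=m(x)\quad\text{almost surely on }\{C\ge x\}.$$

Here $m$ is the first-order change in $S$ produced by $h$. The theorem bounds by $Ph^2$ the information about this change that would be available even if $C$ were observed. Both of our optimality results rest on it.

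## 4. Estimation and inference

### 4.1. Overview

Fix any sequence $\lambda_n>0$ with $\lambda_n\to0$ and $n\lambda_n^3\to\infty$, such as $\lambda_n=n^{-1/4}$. The same sequence serves for every law.

**Step 1.** Compute $\Psi_t(\mathbb P_n)$ and $\phi_{n,t}=\phi_{\mathbb P_n,t}$.

**Step 2.** Compute $u_n=u_{\mathbb P_n}$ and $U_n=n^{-2}\sum_{i,k}\kappa(Z^{(i)},Z^{(k)})=\mathbb P_nu_n/2$.

**Step 3.** Find the minimizer $\beta_{n,t}$ of $\mathbb P_n(\phi_{n,t}-\langle\beta,u_n\rangle)^2+\lambda_n\|\beta\|^2$ over $\beta\in\mathcal H$.

**Step 4.** Compute the estimator and its variance estimator,
$$S_n(t)=\Psi_t(\mathbb P_n)-\langle\beta_{n,t},U_n\rangle,\qquad \sigma_n^2(t)=\mathbb P_n(\phi_{n,t}-\langle\beta_{n,t},u_n\rangle)^2.$$

Let $\Gamma$ be the Gram matrix of the $u_n(Z^{(i)})$, whose entries are finite sums of exponentials, and let $\Phi_t$ be the vector of the $\phi_{n,t}(Z^{(i)})$. Then
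$$S_n(t)=\Psi_t(\mathbb P_n)-\frac1{2n}\mathbf 1^\top\Gamma(\Gamma+n\lambda_nI)^{-1}\Phi_t .$$
One linear system therefore serves for all $t$. For $d=1$ the kernel vanishes, and we recover the Kaplan–Meier estimator wherever the risk set is nonempty.

### 4.2. Large-sample behavior

Let $\beta_t$, which depends on $n$, minimize $P(\phi_t-\langle\beta,u\rangle)^2+\lambda_n\|\beta\|^2$.

**Theorem 3** (asymptotic linearity). *Let $\eta>0$.*

*(a) The following expansion is uniform over the model:*
$$\sup_{P\in\mathcal M}\,nE_P\sup_{t\in D_\eta}\big|S_n(t)-S(t)-\mathbb P_n(\phi_t-\langle\beta_t,u\rangle)\big|^2\to0 .$$

*(b) For every $P\in\mathcal M$ and $t\in D$, we have $S_n(t)-S(t)=\mathbb P_n\phi_t^*+o_P(n^{-1/2})$ and $\sigma_n^2(t)\to\sigma^2(t)$ in probability. Moreover, $n^{1/2}(S_n-S)$ converges weakly in $\ell^\infty(D_\eta)$ to a tight mean-zero Gaussian process with covariance $(t,x)\mapsto P(\phi_t^*\phi_x^*)$.*

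*(c) Let $\tau\in D$, and let $S_n^\circ$ be a proper survival function whose uniform distance from $S_n$ on $[0,\tau]$ is within $1/n$ of the infimum. Then $\sup_{t\le\tau}|S_n^\circ(t)-S_n(t)|=o_P(n^{-1/2})$.*

In particular, Wald intervals based on $\sigma_n(t)$ have the nominal asymptotic coverage whenever $\sigma(t)>0$.

### 4.3. Efficiency

Our first optimality result has no conditions on the law.

**Theorem 4** (local asymptotic minimaxity). *Let $P\in\mathcal M$ and $t\in D$. For an estimator $\theta_n$, define*
$$\mathcal R_{n,\epsilon}(\theta_n)=\sup\big[nE_Q\{\theta_n-\Psi_t(Q)\}^2:\ Q\in\mathcal M,\ \|Q-P\|_{\mathcal B}<\epsilon\big].$$
*Then*
$$\lim_{\epsilon\downarrow0}\liminf_{n\to\infty}\inf_{\theta_n}\mathcal R_{n,\epsilon}(\theta_n)=\lim_{\epsilon\downarrow0}\limsup_{n\to\infty}\mathcal R_{n,\epsilon}\{S_n(t)\}=\sigma^2(t).$$
*The lower bound also holds for estimators that observe all censoring vectors.*

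The semiparametric information bound is instead defined through paths that are differentiable in quadratic mean (van der Vaart, 1998, Chapter 25). It agrees with $\sigma^2(t)$ under the usual restriction on follow-up.

**Condition 1.** There is $\tau\in[0,\infty]^d$ such that $\mathrm{pr}(Y\le\tau)=1$ and $\mathrm{pr}(C\ge\tau)>0$.

This condition can always be enforced by censoring the data at a point $\tau$ with $G(\tau)>0$.

**Theorem 5** (semiparametric efficiency). *For every $P\in\mathcal M$ and $t\in D$, $S_n(t)$ is regular at $P$. Under Condition 1, $\phi_t^*$ is the efficient influence function of $S(t)$ in $\mathcal M$, so $S_n(t)$ attains the information bound. That bound is unchanged if the censoring distribution is known and the censoring vectors are observed.*

## 5. Concluding remarks

We have shown that efficient estimation of a multivariate survival function requires no smoothness of the failure or censoring distribution, and no knowledge of the unobserved censoring times. We do not address van der Laan's conjecture about his particular estimator.

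Condition 1 cannot simply be removed from Theorem 5. Let $T_1=T_2$ and $T_3$ be independent and uniform on $\{1,2\}$, let $C$ be uniform on the permutations of $(0,\infty,\infty)$, and take $t=(1,0,1)$. Along a differentiable path indexed by $\theta$, the event $T_1\ne T_2$ has probability $o(\theta^2)$. The first two coordinates can then be pooled, and the information bound is $(1+\frac32+\frac32)/16=1/4$. At nearby laws that charge all eight values of $T$, the bound tends to $(1+\frac32+3)/16=11/32$. No estimator attains the smaller value uniformly near this law, which is why Theorem 4 is the appropriate general statement.

Our results concern fixed $d$ and first-order asymptotics. We have not studied finite-sample performance or the data-driven choice of $\lambda_n$. Covariate-dependent censoring would need a different argument, since censoring vectors could no longer be exchanged between arbitrary units.

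# Supplementary Material

Section S1 treats the preliminary estimator. Section S2 proves Theorems 1 and 2, Section S3 proves Theorem 3, and Section S4 proves Theorems 4 and 5.

## S1. Analysis of the preliminary estimator

### S1.1. Additional notation and standard results

Unless stated otherwise, $K$ denotes constants depending only on $d$ and $\eta$. Put
$$r_n=\|\mathbb P_n-P\|_{\mathcal B},\qquad o_L(Q)=\sup\{|Q(B)-P(B)|:B\in\mathcal B,\ P(B)\le1/L\}.$$
The class $\mathcal B$ is a Vapnik–Chervonenkis class, so it is Donsker uniformly in $P$. For every $k\ge1$,
$$\sup_n\sup_Pn^{k/2}E_Pr_n^k<\infty,\qquad \lim_{L\to\infty}\limsup_n\sup_PnE_P\,o_L(\mathbb P_n)^2=0\tag{S1}$$
(van der Vaart and Wellner, 1996, Theorems 2.8.2, 2.8.3 and 2.14.1).

We also use the Duhamel equation (Gill and Johansen, 1990). For cumulative hazards $\Lambda,\hat\Lambda$ with product integrals $p,\hat p$ and $p(t)>0$, it states that
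$$\hat p(t)-p(t)=-p(t)\int_{(0,t]}\frac{\hat p(v-)}{p(v)}(\hat\Lambda-\Lambda)(dv).\tag{S2}$$

### S1.2. The influence function

***Proof of (1).*** Write $S_j(v)=S(t_1,\dots,t_{j-1},v,0,\dots,0)$, so that $d(1/S_j)=d\Lambda_j/S_j$. Given $T$, the censoring probabilities cancel, and the $j$th term of the sum in $\phi_t$ has mean
$$1(T_i>t_i\text{ for all }i<j)\left\{\frac1{S_j(0)}-\frac{1(T_j>t_j)}{S_j(t_j)}\right\}.$$
These terms telescope to $1-1(T>t)/S(t)$.

Given $C$, the $j$th term is $1(T_i>t_i\text{ for all }i<j)$ times the integral of a bounded deterministic function against $d1(T_j\le v)-1(T_j\ge v)\,d\Lambda_j(v)$. It therefore has mean zero. ∎

**Lemma 1.** *Let $P\in\mathcal M$ and $t\in D_\eta$, and let $Q$ be any law with $r=\|Q-P\|_{\mathcal B}\le\eta/2$.*

*(a) We have $|\phi_t|\le K$, $|\phi_{Q,t}-\phi_t|\le Kr$ and $|u_Q-u|\le Kr$ pointwise. Also, $|(Q-P)f|\le Kr$ if $f$ is $\phi_t$, a coordinate of $u$, or a product of two such functions.*

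*(b) For every integer $L\ge1$,*
$$|\Psi_t(Q)-S(t)-Q\phi_t|\le K\{Lr^2+o_L(Q)\}.$$
*The left side is also at most $K\|Q-P\|_{\rm TV}^2$.*

*(c) For $0<\epsilon\le1$, the class $\{\phi_t:t\in D_\eta\}$ can be covered by $K\epsilon^{-2d}$ brackets of $L_2(P)$-size $\epsilon$.*

***Proof.*** We mark quantities computed under $Q$ with a hat.

(a) The functions $N_j$, $H_j$ and $\bar H_j$ change by at most $r$. On $(0,t_j]$, the reciprocals of the last two are monotone and bounded by $2/\eta$ under both laws. Integration by parts shows that $\Lambda_j$ and $\int d\Lambda_j/H_j$ change by at most $Kr$. Since $p_j\ge\eta$, (S2) and integration by parts give the same bound for $p_j$. This proves the claims about $\phi_t$.

Each coordinate of $\kappa(z,\cdot)$ is half a signed sum of four indicators of sets in $\mathcal B$, which gives the bound on $u_Q-u$. By symmetry of $\kappa$, each coordinate of $u$ is a signed mixture of such indicators with bounded total mass. The same holds for $\phi_t$, because it is a signed sum of $2d$ bounded nonnegative functions whose upper level sets lie in $\mathcal B$. As $\mathcal B$ is closed under intersection, products are also such mixtures. The last claim follows.

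(b) We have $\hat{\bar H}_j\,d(\hat\Lambda_j-\Lambda_j)=dA_j$, where
$$dA_j=d\hat N_j-\hat{\bar H}_j\,d\Lambda_j=d(\hat N_j-N_j)-(\hat{\bar H}_j-\bar H_j)\,d\Lambda_j .$$
Also, $p_j(v-)/\{p_j(v)\bar H_j(v)\}=1/H_j(v)$. Hence (S2) gives
$$\hat p_j(t_j)-p_j(t_j)=-p_j(t_j)\int_{(0,t_j]}(H_j^{-1}+e_j)\,dA_j,$$
where $|e_j|\le Kr$ and $e_j$ has variation at most $K$. Expanding the product over $j$ gives the linear term $Q\phi_t$. The remainder is at most $Kr^2+\sum_j|\int e_j\,d(\hat N_j-N_j)|$, which yields the total variation bound.

Now partition $(0,t_j]$ into at most $L$ points and $L+1$ intervals, each interval having probability at most $1/L$ under $Y_j$. Each point contributes at most $Kr^2$ to the integral. By integration by parts, each interval contributes at most $Kr^2$ plus $o_L(Q)$ times the variation of $e_j$ on it. Summing proves (b).

(c) Split each axis into at most $\epsilon^{-2}+1$ intervals on which $ER_j(v)$ varies by at most $\epsilon^2$. As $t\in D_\eta$ ranges over one product cell, the indicators $R_j(t_j)$ are constant outside an event $B$ of probability at most $d\epsilon^2$.

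The measures $1(v\le t_j)N_j(dv)$ then vary by at most $K\epsilon^2$ in total variation. The functions $H_j$ and $\bar H_j$ vary by at most $K\epsilon^2$ on common domains, and by (S2) so does $S(t)$. Thus $\phi_t$ varies by at most $K(\epsilon^2+1_B)$ over the cell. Rescaling $\epsilon$ proves (c). ∎

## S2. Proofs for the concordance identities

### S2.1. The exchange identity

***Proof of Theorem 1.*** Exchanging $C$ and $\tilde C$ preserves the law of $(T,C,\tilde T,\tilde C)$. It leaves $M_j$ unchanged, since $M_j$ is the earliest of the four times in coordinate $j$.

If $M_j$ is a failure, then $s_j=\mathrm{sign}(T_j-\tilde T_j)$. If $M_j$ is a censoring, then $s_j=\mathrm{sign}(C_j-\tilde C_j)$. The exchange therefore sends $(M,s)$ to $(M,s^*)$. ∎

For $h\in\mathcal W$, symmetry gives
$$0=P(hu)=E[\{h(Z)+h(\tilde Z)\}\{\psi(M,s)-\psi(M,s^*)\}].$$
A finite signed measure is determined by its distribution function on a dense set. Therefore, for every bounded measurable $\zeta$,
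$$E[\{h(Z)+h(\tilde Z)\}\{\zeta(M,s)-\zeta(M,s^*)\}]=0.\tag{S3}$$
The exchange argument shows that (S3) also holds with $h(Z)$ replaced by any integrable $a(T)+b(C)$, and $h(\tilde Z)$ by $a(\tilde T)+b(\tilde C)$.

### S2.2. Representation on rectangles

We first remove ties between failure and censoring times. Let $F_j$ be the distribution function of $C_j$. Replace $T_j$ by $T_j+F_j(T_j-)$, $C_j$ by $C_j+F_j(C_j)$, and each argument $x_j$ by $x_j+F_j(x_j-)$. Up to null sets, this is a one-to-one, order-preserving change of the observations. It preserves $\{T>x\}$ and turns $\{C\ge x\}$ into $\{C>x\}$.

For the rest of Section S2 we may thus assume that $T,C\in(0,\infty]^d$ and $\mathrm{pr}(T_j=C_j)=0$, and take $G(x)=\mathrm{pr}(C>x)$. Atoms are still allowed. The roles of $T$ and $C$ are now symmetric.

For finite $\tau$, obtain $T^\tau$, $C^\tau$ and $Z^\tau$ by replacing coordinate $j$ with the symbol $\infty$ whenever its time exceeds $\tau_j$. Then $Z^\tau$ is a function of $(T^\tau,C^\tau)$. The values of $(T,C)$ compatible with an observation form a product set. Hence $T$ and $C$ are conditionally independent given $Z$, given $Z^\tau$, or given $Z_1$.

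A *representation* of $h\in L_2(P)$ on a lower set $D'$ is a family of square-integrable functions $a_\tau(T^\tau)$ and $b_\tau(C^\tau)$, $\tau\in D'$, such that
$$E(h\mid Z^\tau)=E(a_\tau+b_\tau\mid Z^\tau),\tag{S4}$$
$$E(a_\tau\mid T^x)=a_x,\qquad E(b_\tau\mid C^x)=b_x\qquad(x\le\tau).\tag{S5}$$
A function $a$ of $T^\tau$ is determined by its moments $E\{a1(T>x)\}$, $x\le\tau$. So (S5) says precisely that these moments, and their counterparts for $b_\tau$, do not depend on $\tau\ge x$.

By conditional independence, $E(a_\tau\mid Z^\tau)$ and $E(b_\tau\mid Z^\tau)$ are uncorrelated. Moreover, $E(a_\tau\mid Z^\tau)=a_\tau$ on $\{C>\tau\}$. Thus (S4) implies
$$G(\tau)Ea_\tau^2\le E\{E(a_\tau\mid Z^\tau)^2\}\le(Ea_\tau)^2+\mathrm{var}\,E(h\mid Z^\tau),\tag{S6}$$
and likewise for $b_\tau$ with $S$ in place of $G$.

**Lemma 2.** *Every mean-zero $h\in L_2(P)$ satisfying (S3) has a representation on $D$ with $Ea_\tau=Eb_\tau=0$.*

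***Proof.*** Fix $\tau\in D$ and write $h_\tau=E(h\mid Z^\tau)$.

*Observations of a single type.* A value of $Z^\tau$ with no censored coordinate can be identified with a value $t$ of $T^\tau$. Let $\bar a(t)$ be the value of $h_\tau$ there. On these points the law of $Z^\tau$ dominates $G(\tau)$ times the law of $T^\tau$, so $\bar a$ is square-integrable. Define $\bar b(c)$ in the same way on the values with no failure.

Let $Vb(t)=E\{b(C^\tau)\mid C^\tau\ge t\}$ and $\tilde Va(c)=E\{a(T^\tau)\mid T^\tau\ge c\}$. On the two kinds of points, (S4) reads
$$a+Vb=\bar a,\qquad b+\tilde Va=\bar b.$$
Both operators map square-integrable functions to bounded ones, and both preserve the value at $(\infty,\dots,\infty)$. On bounded functions vanishing at that point, $\tilde VV$ has supremum norm at most $1-S(\tau)$. Since $\bar b-\tilde V\bar a$ vanishes there, the system has the square-integrable solution
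$$b=\sum_{k\ge0}(\tilde VV)^k(\bar b-\tilde V\bar a),\qquad a=\bar a-Vb.$$

*Observations of mixed type.* We show that $f=E(h-a-b\mid Z^\tau)$ is zero. For disjoint nonempty $A,B\subset\{1,\dots,d\}$, let $\mathcal Z_{AB}$ be the set of values with failures on $A$, censorings on $B$, and $\infty$ elsewhere. We know that $f$ vanishes off the union of these sets. Define
$$\mathcal E=\{M^\tau\in\mathcal Z_{AB},\ s_j=-1\text{ for }j\in A\cup B\},$$
and define $\mathcal E^*$ with $s^*$ in place of $s$. Both events depend only on $(Z^\tau,\tilde Z^\tau)$. In the rest of this step all observations are truncated, and we drop the superscript. Applying (S3) to $h$ and to $a+b$ gives, for bounded $\zeta$,
$$E[\{f(Z)+f(\tilde Z)\}\zeta(M)(1_{\mathcal E}-1_{\mathcal E^*})]=0.$$

Let $q_j(v)=\mathrm{pr}(Y_j<v)$, put $w(z)=\exp\{\theta\sum_jq_j(y_j)\}$ with $\theta>0$, and take $\zeta=w\,\mathrm{sign}(f)$. On $\mathcal E$ we have $M=Z$. Given $Z\in\mathcal Z_{AB}$, the event $\mathcal E$ has probability at least $H(\tau)$. Therefore
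$$H(\tau)P(|f|w1_{\mathcal Z_{AB}})\le E\{|f(\tilde Z)|w(M)1_{\mathcal E}\}+E[\{|f(Z)|+|f(\tilde Z)|\}w(M)1_{\mathcal E^*}].$$

In each of the three terms on the right, $M$ is componentwise no later than the argument of $f$. In some fixed coordinate $j$, it is strictly earlier and comes from the other observation. We may take $j\in A$ for the terms with $f(\tilde Z)$, and $j\in B$ for the term with $f(Z)$. The quantile transformation gives, for every $v$,
$$E\{e^{\theta q_j(Y_j)}1(Y_j<v)\}\le\int_0^{q_j(v)}e^{\theta y}\,dy\le e^{\theta q_j(v)}/\theta .$$
Integrating out the other observation thus bounds each term by $P(|f|w)/\theta$. Summing over $A$ and $B$ yields
$$H(\tau)P(|f|w)\le3^{d+1}P(|f|w)/\theta.$$
For large $\theta$ this forces $f=0$.

*Compatibility.* Since $Ph=0$, we may center both $a$ and $b$. The centered solution $(a_\tau,b_\tau)$ of (S4) is unique, by (S6) applied to the difference of two solutions. For $x\le\tau$, the functions $E(a_\tau\mid T^x)$ and $E(b_\tau\mid C^x)$ solve (S4) at $x$. This proves (S5). ∎

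### S2.3. From rectangles to the whole sample space

The set $D$ need not be an increasing union of rectangles, and its boundary may carry mass. The next lemma deals with both difficulties.

**Lemma 3.** *Suppose that $h\in L_2(P)$ has a representation on $D$. Put $m(x)=E\{a_x1(T>x)\}$ on $D$ and $m(x)=0$ elsewhere.*

*(i) If all $a_\tau$ and $b_\tau$ vanish, then $h=0$.*

*(ii) There is $g(T,C)$ with $Eg^2\le m(0)^2+\mathrm{var}(h)$ such that, for each $x$, $E\{g1(T>x)\mid C\}=m(x)$ almost surely on $\{C>x\}$.*

***Proof.*** We use induction on $d$, over all laws without ties. For $d=0$ all functions are constants and the claims are immediate. A prime denotes deletion of the first coordinate.

In any dimension, (i) has the following consequence for square-integrable $f$ and any finite $\tau$:
$$E(f\mid Z^x)=0\text{ for all }x\in D\cap[0,\tau]\quad\Longrightarrow\quad E(f\mid Z^\tau)=0.\tag{S7}$$
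To see this, replace $T_j$ by $\tau_j+1$ when $T_j>\tau_j$, and $C_j$ by $\tau_j+2$ when $C_j>\tau_j$. The new data are equivalent to $Z^\tau$, and (i) applies to $E(f\mid Z^\tau)$.

*Step 1: boundary atoms.* We extend the representation to
$$D^+=\{(v,x'):\mathrm{pr}(Y_1\ge v,\,Y'>x')>0\}.$$
Let $\tau=(v,\tau')\in D^+\setminus D$. Then $v>0$ is an atom of exactly one of $T_1$ and $C_1$. By symmetry, assume it is an atom of $T_1$. Then $G(\tau)>0$.

As $y\uparrow v$, the martingales $a_{(y,\tau')}$ and $b_{(y,\tau')}$ are bounded in $L_2$ by (S6). Call their limits $a^-$ and $b_\tau$. Define $Z^{\tau-}$ and $T^{\tau-}$ like $Z^\tau$ and $T^\tau$, except that a first coordinate with time $v$ is also replaced by $\infty$. Passing to the limit in (S4) gives
$$E(h-a^--b_\tau\mid Z^{\tau-})=0.\tag{S8}$$

Next we find a square-integrable function $a^+$ of $X=(T')^{\tau'}$ such that
$$E(h-a^+-b_\tau\mid Z^\tau)=0\quad\text{on }\{Y_1>v\}.\tag{S9}$$
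If this event is null, then so is $\{T_1>v\}$, and we take $a^+=0$.

Otherwise, condition on $Y_1>v$. This gives a model for $(T',C')$ whose at-risk set is $D_v=\{x':(v,x')\in D\}$. In that model, the restrictions of $a_{(v,x')}$ and $b_{(v,x')}$ represent the conditional mean of $h$ given $Z'$. Let $g^+$ be supplied by (ii) in dimension $d-1$, and put $a^+=E(g^+\mid X,\,C'>\tau')$ in the conditional model. It is square-integrable because $G(\tau)>0$.

For $x'\in D_v\cap[0,\tau']$, comparing moments shows that $E\{a^+\mid(T')^{x'}\}$ is the restriction of $a_{(v,x')}$. Since $C_1$ has no atom at $v$, we also have $E(b_\tau\mid C^{(v,x')})=b_{(v,x')}$. Now (S7) in dimension $d-1$ gives (S9).

It remains to treat $\{Y_1=v\}$. On this event, $k=E(h-b_\tau\mid Z^\tau)$ is a function of $(Z')^{\tau'}$. Put
$$\pi(X)=\mathrm{pr}(T_1=v\mid X),\qquad \rho(X)=E\{a^-1(T_1\ge v)-a^+1(T_1>v)\mid X\}.$$
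By (S8) and (S9), every bounded function $\zeta$ of $(Z')^{\tau'}$ satisfies
$$E\{\pi(X)1(C_1>v)\,k\zeta\}=E\{\rho(X)1(C_1>v)\,\zeta\}.\tag{S10}$$

Let $a^0(X)$ be the value of $k$ at the uncensored observation $X$. Given $T$, the event that $C_1>v$ and $(Z')^{\tau'}$ has no censored coordinate has probability at least $G(\tau)$. It follows that $a^0\,1(T_1=v)$ is square-integrable. Taking $\zeta$ supported on uncensored observations in (S10) gives $\rho=\pi a^0$.

Define $a_\tau$ to be $a^-$, $a^0$ or $a^+$ according to whether $T_1<v$, $T_1=v$ or $T_1>v$. The identity $\rho=\pi a^0$ says that $E(a_\tau\mid T^{\tau-})=a^-$. Then (S8), (S10) and (S9) give (S4) on $\{Y_1<v\}$, $\{Y_1=v\}$ and $\{Y_1>v\}$, respectively.

To check (S5), let $x\le\tau$. If $x\in D$, the moments of $a_\tau$ and $b_\tau$ at $x$ are the original ones. If $x\notin D$, then $x_1=v$ and $S(x)=0$. In that case the moment of $a_\tau$ is zero, and the moment of $b_\tau$ is the left limit in $x_1$ of the original moments. None of these values depends on $\tau$, so we have a representation on $D^+$. If the original representation vanishes, so does the extension.

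*Step 2: conditioning on the first coordinate.* Fix a finite set $\mathcal X$ of arguments. Let $\mathcal Q$ be a countable set containing the nonnegative rationals, the atoms of $Y_1$, and all coordinates of points of $\mathcal X$.

For each $x'$, let $I(x')=\{v:(v,x')\in D^+\}$. This is an initial interval, and
$$\mathrm{pr}\{Y_1\notin I(x'),\,Y'>x'\}=0.\tag{S11}$$
If $I(x')$ has a largest element, that element is an atom of $Y_1$.

For almost every $z_1=(y_1,\delta_1)$, conditioning on $Z_1=z_1$ gives a model without ties in dimension $d-1$. Call its at-risk set $D_{z_1}$. By (S11), for almost every $z_1$ and every $x'\in D_{z_1}\cap\mathcal Q^{d-1}$, there is $v\in I(x')\cap\mathcal Q$ with $v\ge y_1$. With $\tau=(v,x')$, define
$$a_{x'}^{z_1}=E\{a_\tau\mid Z_1=z_1,(T')^{x'}\},\qquad b_{x'}^{z_1}=E\{b_\tau\mid Z_1=z_1,(C')^{x'}\}.$$

On $\{Y_1\le v\}$, the variable $Z^\tau$ determines $Z_1$. These functions therefore satisfy (S4) for $h(z_1,\cdot)$ in the conditional model. On the same event, the conditioning variables for $a_{x'}^{z_1}$ are functions of $(T^\tau,C)$, and those for $b_{x'}^{z_1}$ are functions of $(T,C^\tau)$. By (S5), the definitions do not depend on $v$ and are compatible in $x'$. Only countably many null sets are involved.

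Every point of $D_{z_1}$ lies below a rational point of $D_{z_1}$. Taking conditional expectations thus extends the family to a representation of $h(z_1,\cdot)$ on $D_{z_1}$. Claim (i) now follows from the induction hypothesis.

For (ii), let $m_{z_1}$ be the moment function of this representation, and let $g_{z_1}(T',C')$ be given by the induction hypothesis. To make it measurable in $z_1$, project it onto the span of the functions $1(T'>x',\,C'>x',\,C'\in A)$. Here $x\in\mathcal X$, and $A$ ranges over the cells of the finite partition generated by the sets $\{c':c'>x'\}$, $x\in\mathcal X$.

The projection preserves the required identities for $x\in\mathcal X$ and does not increase the norm. Its coefficients can be taken to be Borel functions of finitely many conditional probabilities and values $m_{z_1}(x')$. Hence $g=g_{Z_1}(T',C')$ is measurable, and
$$Eg^2\le E\{m_{Z_1}(0)^2\}+E\,\mathrm{var}(h\mid Z_1).$$
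For $\tau=(v,0)\in D^+$, we have $m_{Z_1}(0)=E(a_\tau\mid Z^\tau)$ on $\{Y_1\le v\}$. Let $v$ exhaust $I(0)$. Then (S6), (S11) and monotone convergence give
$$E\{m_{Z_1}(0)^2\}\le m(0)^2+\mathrm{var}\,E(h\mid Z_1).$$
Therefore $Eg^2\le m(0)^2+\mathrm{var}(h)$.

*Step 3: integrating out the first coordinate.* Let $x\in\mathcal X$. If $x\notin D$, then $S(x)=0$ or $G(x)=0$, and the identity in (ii) is trivial.

Let $x\in D$, and take $\tau=(v,x')\in D^+$ with $x_1\le v\in\mathcal Q$. On $\{C>x,\,Y_1\le v\}$, conditional independence given $Z_1$ yields
$$E\{g1(T'>x')\mid Z_1,C\}=E\{a_\tau1(T'>x')\mid Z_1,C\}.$$
This includes the case $x'\notin D_{Z_1}$. There, $\mathrm{pr}(T'>x'\mid Z_1)=0$ almost surely on $\{C>x\}$, so both sides vanish.

On $\{C>x\}$ we have $1(T_1>x_1)=1(Y_1>x_1)$. Multiplying by $1(x_1<Y_1\le v)$ and conditioning on $C$ therefore gives, on that event,
$$E\{g1(T>x,\,Y_1\le v)\mid C\}=m(x)-1(C_1>v)E\{a_\tau1(T>\tau)\}.$$
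By the Cauchy–Schwarz inequality and (S6), the $L_1$-norm of the last term on $\{C>x\}$ is at most
$$G(\tau)\{S(\tau)Ea_\tau^2\}^{1/2}\le\big[\{m(0)^2+\mathrm{var}(h)\}H(\tau)\big]^{1/2}.$$
Let $v$ exhaust $I(x')$. By (S11), $H(\tau)\to0$, and the left side of the preceding identity converges to $E\{g1(T>x)\mid C\}$ on $\{C>x\}$. This proves the identity for all $x\in\mathcal X$.

Finally, for each $x$ the functions $g$ satisfying the norm bound and the identity at $x$ form a weakly compact subset of $L_2$. We have shown that these sets have the finite intersection property, so they have a common element. ∎

***Proof of Theorem 2.*** Take the centered representation from Lemma 2. For $x\in D$, $\phi_x$ is a function of $Z^x$. By (S4) and (1),
$$P(h\phi_x)=E\{(a_x+b_x)\phi_x\}=E\{a_x1(T>x)\}.$$
The two definitions of $m$ therefore agree, and $m(0)=0$. Apply Lemma 3(ii) and return to the original time scale. ∎

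## S3. Asymptotic analysis of the estimator

***Proof of Theorem 3.*** Write $\lambda=\lambda_n$, and take $n$ large enough that $\lambda\le1\le n\lambda$.

(a) Put $\Sigma=P(u\otimes u)$ and $\gamma_t=P(\phi_tu)$, and likewise $\Sigma_n=\mathbb P_n(u_n\otimes u_n)$ and $\gamma_{n,t}=\mathbb P_n(\phi_{n,t}u_n)$. Then $\beta_t=(\Sigma+\lambda)^{-1}\gamma_t$ and $\beta_{n,t}=(\Sigma_n+\lambda)^{-1}\gamma_{n,t}$. Comparing the ridge criterion with its value at zero gives $\|\beta_t\|\le K\lambda^{-1/2}$.

On $\{r_n\le\eta/2\}$, Lemma 1(a) gives, for all $t\in D_\eta$,
$$\|\Sigma_n-\Sigma\|+\|\gamma_{n,t}-\gamma_t\|+\|U_n\|\le Kr_n.$$
Consequently,
$$\|\beta_{n,t}-\beta_t\|=\big\|(\Sigma_n+\lambda)^{-1}\{\gamma_{n,t}-\gamma_t-(\Sigma_n-\Sigma)\beta_t\}\big\|\le Kr_n\lambda^{-3/2}.\tag{S12}$$

By Theorem 1, $U_n-\mathbb P_nu=(\mathbb P_n-P)^{\otimes2}\kappa$. This is a degenerate V-statistic with a bounded kernel, so $E\|U_n-\mathbb P_nu\|^2\le Kn^{-2}$. On $\{r_n\le\eta/2\}$, the remainder in (a) is at most
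$$K\big\{Lr_n^2+o_L(\mathbb P_n)+\lambda^{-3/2}r_n^2+\lambda^{-1/2}\|U_n-\mathbb P_nu\|\big\},$$
by Lemma 1(b) and (S12). By (S1), $n$ times its second moment is at most
$$K\big\{L^2/n+nE\,o_L(\mathbb P_n)^2+(n\lambda^3)^{-1}\big\}.$$
This tends to zero uniformly in $P$ when first $n$ and then $L$ tend to infinity.

On $\{r_n>\eta/2\}$ the remainder is bounded by a fixed polynomial in $n$, because $|\phi_{n,t}|\le2dn^2$. By (S1), the probability of this event decays faster than every power of $n$, uniformly in $P$. This proves (a).

(b) As $\lambda\to0$, the ridge fit $\langle\beta_t,u\rangle$ converges in $L_2(P)$ to the projection of $\phi_t$ onto the closure of $\{\langle\beta,u\rangle:\beta\in\mathcal H\}$. Its residual thus converges to $\phi_t^*$. All these functions have mean zero, so (a) gives asymptotic linearity and convergence of finite-dimensional distributions.

By Lemma 1(a) and (S12), the estimated residual differs uniformly from $\phi_t-\langle\beta_t,u\rangle$ by $O_P\{(n\lambda^3)^{-1/2}\}$. Markov's inequality and the law of large numbers then give $\sigma_n^2(t)\to\sigma^2(t)$ in probability.

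For tightness, use the semimetric $\varrho(t,x)=\|\phi_t-\phi_x\|_{L_2(P)}$. By Lemma 1(c), its covering numbers grow polynomially, and $n^{1/2}\mathbb P_n\phi_t$ is asymptotically equicontinuous.

The function $\langle\beta_t-\beta_x,u\rangle$ is the ridge fit of $\phi_t-\phi_x$. Its $L_2(P)$-norm is at most $\varrho(t,x)$, and its supremum norm is at most $2\lambda^{-1/2}\varrho(t,x)$. Since $n\lambda\ge1$, Bernstein's inequality bounds the sub-exponential norm of $n^{1/2}\mathbb P_n\langle\beta_t-\beta_x,u\rangle$ by $K\varrho(t,x)$. Processes with such increments are asymptotically equicontinuous whenever the logarithm of the covering number is integrable (van der Vaart and Wellner, 1996, Theorem 2.2.4). Weak convergence follows.

(c) The support of a tight mean-zero Gaussian law is the closure of its reproducing kernel Hilbert space (van der Vaart and van Zanten, 2008, Lemma 5.1). For the limit on $[0,\tau]$, the elements of that space have the form $t\mapsto P(h\phi_t)$ with $h\in\mathcal W$. By Theorem 2, such an element equals $m_a(t)=E\{a(T)1(T>t)\}$, where $a=E(g\mid T,\,C\ge\tau)$ has mean zero.

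It is therefore a uniform limit of functions $m_a$ with $a$ bounded and of mean zero. For each such $a$, $S+n^{-1/2}m_a$ is a proper survival function once $n$ is large.

Given $\epsilon>0$, finitely many open $\epsilon$-balls centered at such functions $m_a$ have total limiting probability above $1-\epsilon$. By the portmanteau theorem, $S_n$ is within $\epsilon n^{-1/2}$ of a proper survival function with probability at least $1-\epsilon-o(1)$. This proves (c). ∎

## S4. Efficiency calculations

***Proof of Theorem 4.*** *Upper bound.* Fix $\beta\in\mathcal H$ and $\epsilon\le H(t)/2$. Here $K$ may depend on $H(t)$. By Theorem 3(a) and the definition of the ridge coefficient, uniformly over the neighborhood,
$$nE_Q\{S_n(t)-\Psi_t(Q)\}^2\le Q(\phi_{Q,t}-\langle\beta,u_Q\rangle)^2+\lambda_n\|\beta\|^2+o(1).$$
By Lemma 1(a), the first term on the right is at most $P(\phi_t-\langle\beta,u\rangle)^2+K(1+\|\beta\|)^2\epsilon$. Let $n\to\infty$ and $\epsilon\downarrow0$, and then take the infimum over $\beta$. The resulting bound is $\sigma^2(t)$.

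*Lower bound.* We may assume $\sigma(t)>0$. Apply Theorem 2 to $h=\phi_t^*$. This gives $m(0)=0$, $m(t)=\sigma^2(t)$ and $Eg^2\le\sigma^2(t)$.

Fix $\alpha\in(0,1)$. Choose finite grids $\mathcal X_j$ containing $0$ and $t_j$ such that each open gap, including the unbounded one, has probability at most $\alpha$ under both $T_j$ and $C_j$. Let $\mathcal X=\prod_j\mathcal X_j$.

Round each finite $C_j$ down to the grid to obtain $\bar C$. Round each $T_j$ up to the grid, using $1+\max\mathcal X_j$ if no grid point is available, to obtain $\bar T$. For $x\in\mathcal X$,
$$\{\bar T>x\}=\{T>x\},\qquad \{\bar C\ge x\}=\{C\ge x\}.$$
Let $\bar F$ be the mixture, with weights $1-\alpha$ and $\alpha$, of the law of $\bar T$ and the uniform law on the product set of possible rounded values.

The observed-data law generated by $\bar F$ and $\bar C$ is within $K\alpha$ of $P$. Indeed, with either $T$ or $C$ held fixed, the event $Z\in B$ for $B\in\mathcal B$ restricts each coordinate of the other vector to a union of two intervals. Rounding changes membership in an interval with probability at most $4\alpha$.

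The functions $1(\cdot>x)$, $x\in\mathcal X$, form a basis of $L_2(\bar F)$. Hence there is a function $a$ with
$$\int a\,1(\cdot>x)\,d\bar F=m(x)\qquad(x\in\mathcal X).$$
Consider the failure laws $(1+\theta a)\,d\bar F$, with censoring vector $\bar C$. For small $\alpha$ and small $|\theta|$, these generate laws in the $\epsilon$-neighborhood of $P$. The survival probability at $t$ is linear in $\theta$ with slope $\sigma^2(t)$.

Now reveal $\bar C$ along with the data. Given $\bar C=c$, the score at $\theta=0$ is the projection of $a$ onto the span of $\{1(\cdot>x):x\in\mathcal X,\,x\le c\}$. For $f=\sum_{x\le\bar C}\xi_x1(\cdot>x)$, Theorem 2 gives, almost surely,
$$\Big(\int af\,d\bar F\Big)^2=\Big\{\sum_{x\le \bar C}\xi_xm(x)\Big\}^2=\big[E\{gf(T)\mid C\}\big]^2\le\frac{E(g^2\mid C)}{1-\alpha}\int f^2\,d\bar F .$$
The Fisher information $J(\theta)$ of this finite model is continuous near zero, and the display shows that $J(0)\le\sigma^2(t)/(1-\alpha)$.

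Take a smooth prior supported on a small interval around zero, with finite Fisher information $J_0$. The van Trees inequality (Gill and Levit, 1995) bounds the Bayes risk of every estimator below by
$$\frac{\sigma^4(t)}{n\sup_\theta J(\theta)+J_0},$$
where the supremum is over that interval. Letting $n\to\infty$ and then shrinking the interval gives
$$\liminf_n\inf_{\theta_n}\mathcal R_{n,\epsilon}(\theta_n)\ge(1-\alpha)\sigma^2(t).$$
Finally, let $\alpha\downarrow0$. ∎

***Proof of Theorem 5.*** Let $P_\theta$ be a path in $\mathcal M$ through $P$ that is differentiable in quadratic mean with score $h$. Since $\kappa$ is bounded and $P_\theta^{\otimes2}\kappa=0$, we have $h\in\mathcal W$.

Also, $\|P_\theta-P\|_{\rm TV}=O(|\theta|)$. Lemma 1(b) then shows that $\Psi_t(P_\theta)$ has derivative $P(h\phi_t)=P(h\phi_t^*)$ at zero. Thus $\phi_t^*$ is a gradient, and regularity follows from Theorem 3(b) and Le Cam's third lemma.

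Now assume Condition 1. Apply Theorem 2 to $\phi_t^*$, and set $a(T)=E(g\mid T,\,C\ge\tau)$. Then $a$ is square-integrable with mean zero, and $E\{a1(T>x)\}=m(x)$ for all $x\le\tau$.

Every $x\in D$ satisfies $x\le\tau$, while every $x\notin D$ has $S(x)=0$ or $G(x)=0$. Therefore, for all $x$ and all Borel sets $B$,
$$E\{(g-a)1(T>x,\ C\ge x,\ C\in B)\}=0.$$
These events form a $\pi$-system. They generate $\sigma(Z,C)$ up to null sets, as is seen by letting $x_j$ range over the rationals and the atoms of $T_j$. Hence $E(a\mid Z)=E(g\mid Z)$.

Call this function $h_a$. It satisfies $Ph_a^2\le Eg^2\le\sigma^2(t)$. It is also the observed-data score of a path that perturbs only the law of $T$, with score $a$, so $h_a\in\mathcal W$. By (1),
$$P(h_a\phi_t^*)=P(h_a\phi_t)=E\{a1(T>t)\}=\sigma^2(t).$$
It follows that $P(h_a-\phi_t^*)^2\le0$. The gradient $\phi_t^*$ is therefore itself a score, and so it is the efficient influence function.

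The path just used keeps the censoring law fixed, and its score does not change when $C$ is observed, because $E(a\mid Z,C)=E(a\mid Z)$. This proves the last assertion. ∎
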